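# Integral splitting of the K-theory of fields, and Suslin's Hurewicz conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every field $F$ and every $n$, the kernel of $K_n^M(F)\to K_n(F)$ is killed by $2$. After inverting $2$, the group $K_n(F)$ is a direct sum of motivic cohomology groups of $F$, with Milnor K-theory as one summand. No prime has to be inverted if $F$ has positive characteristic or contains $\sqrt{-1}$. We also prove Suslin's conjecture on the image of $K_n(F)\to K_n^M(F)$ in all degrees and for all infinite fields.

## 1. Introduction

The natural map $\iota_n\colon K_n^M(F)\to K_n(F)$ is an edge map of the motivic spectral sequence, which computes $K_n(F)$ from the groups $H^{2w-n}(F,\mathbb Z(w))$. How large can its kernel be? More generally, does the spectral sequence degenerate, and does its filtration split, with integral coefficients?

### Previous results

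For infinite $F$, Suslin [Su] constructed a Hurewicz map $h_n\colon K_n(F)\to K_n^M(F)$ with $h_n\iota_n=\pm(n-1)!$. So $\ker\iota_n$ is killed by $(n-1)!$. The map $\iota_n$ is injective for $n\le3$, but $\iota_4$ kills the nonzero symbol $\{-1,-1,-1,-1\}$ over $\mathbb Q$; see [W, VI.4].

The strongest further results I know are due to Kahn.

- With **finite coefficients**, he split the spectral sequence, excluding the exceptional fields defined below at the prime $2$ [K2].
- With **integral coefficients**, he proved degeneration and the injectivity of $\iota_n$ for fields **containing a separably closed field** [K3, Theorem 4.1]. For general fields he records a splitting after inverting $(n-1)!$.

Bachmann, Burklund and Xu [BBX] computed the *completed* motivic stable stems of a large class of fields.

Suslin conjectured that the image of $h_n$ is $(n-1)!K_n^M(F)$. The case $n=3$ follows from work of Merkurjev–Suslin and Rost. In characteristic different from $2$ and $3$, the case $n=5$ is due to Asok–Fasel–Williams [AFW] and the case $n=4$ to Röndigs [Rö]. These are the cases listed as known in August 2026 in [X, Remark 3.3.14].

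### New results

Call $F$ *exceptional* if it has characteristic $0$ and $F\cap\mathbb Q(\mu_{2^\infty})$ is real. Fields of positive characteristic, and fields containing $\sqrt{-1}$ or $\sqrt{-2}$, are not exceptional.

**Theorem A.** *Let $F$ be any field. Put $\Lambda=\mathbb Z[1/2]$ if $F$ is exceptional and $\Lambda=\mathbb Z$ otherwise. The motivic spectral sequence of $F$ with coefficients in $\Lambda$ degenerates, and its filtration splits:*
$$K_n(F)\otimes\Lambda\;\cong\;\bigoplus_{w=0}^nH^{2w-n}(F,\Lambda(w)).$$
*In particular $\iota_n\otimes\Lambda$ is split injective. For every field and every $n$, the kernel of $\iota_n$ is killed by $2$.*

The bound $2$ is optimal, by the example above. I do not claim that the splitting is natural, and I do not determine the exact kernel for exceptional fields.

**Theorem B.** *Let $\ell\ne\operatorname{char}F$ be a prime. If $\ell=2$, assume that $F$ is not exceptional. Then the Hurewicz map of the motivic sphere spectrum,*
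$$\pi_{-q,-w}(\mathbf 1_F)_{(\ell)}\longrightarrow H^q(F,\mathbb Z_{(\ell)}(w)),$$
*is surjective for all $q$ and $w$.*

**Theorem C.** *For every infinite field $F$ and every $n\geq 1$, the image of $h_n$ is $(n-1)!K_n^M(F)$.*

### Method

Our method resembles an argument in [Rö]. There, after $\mathbb P^1$-stabilization, a question about arbitrary fields becomes a question about maps of modules over Milnor–Witt K-theory. Such maps can be computed on generators defined over very small fields, where topology is available.

We allow transfers as well as products with symbols. Modulo $\ell^\nu$, this generates every integral motivic cohomology class from constants that lift to the sphere spectrum. Obstructions of finite exponent therefore vanish, which leads to Theorems A and B. For Theorem C we again reduce to constants and use complex realization.

Lemmas 3.1 and 5.3 are variants of Kahn's comparison theorems [K1]. The use of transfers of Bott elements comes from [K2].

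We do not use the degree-four theorem of [Rö]. The last step of its proof takes the kernel of $2\colon K^{MW}_*\to K^M_*/12$ to be generated by $\eta$ and $6$, but that kernel also contains $[-1]$. Our proof covers degree four independently.

## 2. Conventions and quoted results

Let $k$ be the prime field of $F$. For a motivic spectrum $E$ over $k$, put $E^{q,w}(F)=[\mathbf 1_F,\Sigma^{q,w}E_F]$. These groups commute with filtered unions of fields. They carry products with the symbols $[a]\in K_1^{MW}(F)=\mathbf 1^{1,1}(F)$, and transfers for finite separable extensions. **Every map of spectra commutes with both operations.** For motivic cohomology they are the usual products and transfers.

Unless stated otherwise, $\ell\ne\operatorname{char}F$ is a prime and $m>2$ is a power of $\ell$. Fix a unital multiplication on the mod $m$ Moore spectrum [AT]. It induces the usual product on mod $m$ cohomology. Powers are bracketed from the left, so associativity is not needed.

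We use the following results.

**(Q1) The norm residue theorem** [V3; W, VI.4]. We have $H^q(F,\mathbb Z(w))=0$ for $q>w$, and $H^w(F,\mathbb Z(w))=K_w^M(F)$. For $q\le w$,
$$H^q(F,\mathbb Z/\ell^\nu(w))=H^q_{et}(F,\mu_{\ell^\nu}^{\otimes w}).$$
Also $H^q_{et}(F,\mathbb Z_{(\ell)}(q))=K_q^M(F)_{(\ell)}$ and $H^{q+1}_{et}(F,\mathbb Z_{(\ell)}(q))=0$.

**(Q2) The characteristic** [GL]. If $\operatorname{char}F=p>0$, then $H^q(F,\mathbb Z/p^\nu(w))=0$ for $q\ne w$, and $K_n^M(F)/p^\nu\cong K_n(F)/p^\nu$.

**(Q3) The slice tower** [L1]. Write $f_t=f_tKGL$ and $kgl=f_0$. Then $f_t\simeq\Sigma^{2t,t}kgl$ and $f_t/f_{t+1}\simeq\Sigma^{2t,t}H\mathbb Z$. Put $K_n^{\ge w}(F)=kgl^{2w-n,w}(F)$. The motivic spectral sequence comes from the exact sequences
$$K_n^{\ge w+1}(F)\to K_n^{\ge w}(F)\to H^{2w-n}(F,\mathbb Z(w))\to K_{n-1}^{\ge w+1}(F).\tag{2.1}$$
We have $K_n^{\ge0}(F)=K_n(F)$ and $K_n^{\ge w}(F)=0$ for $w>n$. The map from $K_n^{\ge n}(F)=K_n^M(F)$ to $K_n(F)$ is $\pm\iota_n$.

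**(Q4) Adams operations** [Ri, §5]. For $g\ge2$ there are commuting stable operations $\psi^g$ on $KGL[1/g]$. The operation $\psi^g$ acts on the slice tower, and acts by $g^t$ on $f_t/f_{t+1}$. By (Q3), the operator $\prod_{t=1}^{w-q}(\psi^g-g^t)$ kills $f_1^{q,w}(F)[1/g]$.

**(Q5) Small fields.** If $F_0$ is a finite field or a totally imaginary number field, then $H^s(F_0,\mathbb Z_{(\ell)}(t))=0$ for $s\ge3$. Indeed, we may assume $t\geq s$. The group is torsion by the computations of Quillen and Borel, so it is a quotient of $H^{s-1}(F_0,\mathbb Q_\ell/\mathbb Z_\ell(t))$. That group vanishes because $\operatorname{cd}_\ell F_0\le2$ and, for $s=3$, by the Tate–Soulé vanishing theorem. See [W, VI.8].

Let $U_F\subset\mathbb Z_\ell^\times$ be the image of the cyclotomic character. Call $F$ *good* (at $\ell$) if $U_F$ is torsion-free. We use these elementary facts.

- If $F$ is good, then $U_F$ is procyclic, and it is either trivial or open.
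- For odd $\ell$, the field $F(\mu_\ell)$ is good and has degree prime to $\ell$ over $F$.
- For $\ell=2$, good means not exceptional.
- Extensions of good fields are good.
- A good field contains a good finite extension of $k$. Good number fields are totally imaginary.

## 3. Lifting motivic cohomology to the sphere

**Lemma 3.1.** *Let $F$ be good and $q,j\ge0$. Then $H^q(F,\mathbb Z/m(q+j))$ is generated by classes $\operatorname{tr}_{L/F}(a\cdot b)$, where $L/F$ is finite separable, $a\in K_q^M(L)$ is a symbol, and $b\in H^0(L,\mu_m^{\otimes j})$.*

*Proof.* The group $G=\operatorname{Gal}(F(\mu_m)/F)$ is cyclic. Put $T=\mu_m^{\otimes j}$, and form the exact sequence
$$0\to Q\to\Pi=\bigoplus_{G'\subset G}\ \bigoplus_{b\in T^{G'}}\mathbb Z[G/G']\to T\to0,$$
where the trivial coset in the summand $(G',b)$ maps to $b$.

For each subgroup $G'$, the map $\Pi^{G'}\to T^{G'}$ is onto and $H^1(G',\Pi)=0$. Hence $H^1(G',Q)=0$. By the Endo–Miyata theorem [EM], a lattice with this property over a cyclic group is a direct summand of a permutation lattice. Shapiro's lemma and (Q1) give $H^{q+1}_{et}(F,Q\otimes\mathbb Z_{(\ell)}(q))=0$. Therefore
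$$H^q_{et}(F,\Pi\otimes\mathbb Z_{(\ell)}(q))\to H^q_{et}(F,\mu_m^{\otimes(q+j)})$$
is onto. The summand $(G',b)$ of the source is $K_q^M(L)_{(\ell)}$, with $L=F(\mu_m)^{G'}$. On it the map is $a\mapsto\operatorname{tr}_{L/F}(a\cdot b)$. ∎

**Lemma 3.2.** *If $\zeta\in L$ is a primitive $m$-th root of unity, then $m[\zeta]=0$ and $[\zeta]^2=0$ in $K_*^{MW}(L)$.*

*Proof.* We use the standard relations of [Mo, §3.1]. If $m$ is odd, then $\zeta$ is a square, so $\eta[\zeta]=0$. If $4\mid m$, then $\langle-1\rangle=1$. In both cases $[\zeta^s]=s[\zeta]$ for all $s$, so $m[\zeta]=0$.

Next, $[\zeta]^2=[\zeta][-1]$ and $2[-1]=-\eta[-1]^2$. In both cases this gives $2[\zeta]^2=0$, which finishes the proof for odd $m$. If $4\mid m$, then $[\zeta]^2=[\zeta][\zeta^{m/2}]=(m/2)[\zeta]^2=0$. ∎

**Proposition 3.3.** *Let $F$ be good. The reduction modulo $m$ of any $x\in H^q(F,\mathbb Z_{(\ell)}(w))$ lies in the image of $(\mathbf 1/m)^{q,w}(F)$.*

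*Proof.* The reduction is zero unless $0\le q\le w$. If $q=w$, it is a sum of symbols. So assume $q\geq 0$ and $j=w-q>0$.

The closed subgroups $U_s=\{u\in U_F:u^j\equiv1\bmod\ell^s\}$ decrease with $s$. Their intersection is trivial, because $U_F$ is torsion-free. By compactness, $U_s\subset1+m\mathbb Z_\ell$ for some $s$.

Put $m'=\ell^sm$. By Lemma 3.1, $x$ modulo $m'$ is a sum of classes $\operatorname{tr}_{L/F}(a\cdot b)$ with $b\in H^0(L,\mu_{m'}^{\otimes j})$. If the reduction $\bar b$ of $b$ modulo $m$ is nonzero, then $b$ has order greater than $\ell^s$. In that case $U_L\subset U_s$, so $\mu_m\subset L$.

For such $L$, Lemma 3.2 gives an element $\tilde\tau\in(\mathbf 1/m)^{0,1}(L)$ with Bockstein $[\zeta]$. Its Hurewicz image generates $H^0(L,\mu_m)$. So a multiple of $\tilde\tau^j$ lifts $\bar b$. Multiplying by symbols and transferring gives a lift of $x$ modulo $m$. ∎

**Corollary 3.4.** *Let $J\to H\mathbb Z_{(\ell)}$ be a map of $\ell$-local motivic spectra through which the unit factors, and let $C$ be its cofiber. Suppose that $F$ is good and that $C^{q,w}(F)$ has finite exponent. Then $J^{q,w}(F)\to H^q(F,\mathbb Z_{(\ell)}(w))$ is onto.*

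*Proof.* The composite $\mathbf 1/m\to H\mathbb Z/m\to C/m$ is zero. By Proposition 3.3, the image of any class $x$ in $C^{q,w}(F)$ dies in $(C/m)^{q,w}(F)$. It is therefore divisible by $m$. Taking $m$ large shows that it is zero. ∎

**Proof of Theorem B.** By a transfer of degree prime to $\ell$, we may assume that $F$ is good. By continuity, we may assume that $F$ is finitely generated over a good finite extension $k_0$ of $k$. Then $k_0$ is perfect and has finite cohomological dimension. In characteristic $2$, replace $k_0$ by its $\mathbb Z_2$-extension and $F$ by the compositum. This is allowed by continuity and transfer, since $\ell$ is then odd.

The cofiber of $\mathbf 1_{(\ell)}\to H\mathbb Z_{(\ell)}$ is $\Sigma f_1\mathbf 1_{(\ell)}$ [L1]. We use two theorems about the sphere.

- Suppose that $k_0$ is perfect, of finite cohomological dimension, and infinite if of characteristic $2$. For $F/k_0$ finitely generated, the slice filtration on each group $(f_1\mathbf 1_{(\ell)})^{a,b}(F)$ is finite [L2, §7].
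- Each slice $s_t\mathbf 1_{(\ell)}$ with $t>0$ is a finite sum of shifts of motivic Eilenberg–MacLane spectra of finite groups. These are the Adams–Novikov Ext groups of internal degree $2t$ [RSO, Theorem 2.12].

So these homotopy groups have finite exponent, and Corollary 3.4 applies. ∎

## 4. Proof of Theorem A

This section uses Corollary 3.4 but not Theorem B.

**Proposition 4.1.** *For all $q,w$, the map $kgl^{q,w}(F)\otimes\Lambda\to H^q(F,\Lambda(w))$ is split surjective.*

*Proof.* We may assume $q\le w$. Let $R$ be a localization of $\mathbb Z$ in which some integer $g\ge2$ is invertible. Put
$$\psi=\psi^g,\qquad B=kgl^{q,w}(F)\otimes R,\qquad H=H^q(F,R(w)),\qquad P(T)=\prod_{t=1}^{w-q}(T-g^t).$$
Note that $P(1)\ne0$. Let $\pi\colon B\to H$ be the natural map. The operation $\psi$ is the identity on $H$. By (Q4), $P(\psi)$ kills $f_1^{q,w}(F)\otimes R$ and $f_1^{q+1,w}(F)\otimes R$. Hence
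$$P(\psi)\ker\pi=0,\qquad P(1)\operatorname{coker}\pi=0.\tag{4.1}$$
Call a section of $\pi$ *invariant* if it takes values in the fixed subgroup $B^\psi$.

*Step 1. If $P(1)$ acts invertibly on $H$, there is an invariant section.*

By (4.1), $\pi$ is onto, and $P(\psi)$ induces a map $H\to B^\psi$ lifting multiplication by $P(1)$. Precompose it with $P(1)^{-1}$.

This applies to $g=2$ and $R=\mathbb Z[1/D]$, where $D=2|P(1)|$. It also applies to $R=\mathbb Z_{(p)}$ when $p=\operatorname{char}F>0$. Indeed, $P=1$ if $q=w$, and $H$ is uniquely divisible by (Q2) if $q<w$.

In Steps 2 and 3, let $R=\mathbb Z_{(\ell)}$, localize all spectra at $\ell$, and assume that $F$ is good.

*Step 2. The map $B^\psi\to H$ is onto.*

Since $\psi$ is the identity on the zero slice, $\psi-1$ lifts to a map $\varphi\colon kgl\to f_1$. By the universal property of $f_1$, the restriction of $\varphi$ to $f_1$ is $\psi-1$.

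Let $J$ be the fiber of $\varphi$. The unit of $kgl$ lifts to $J$, because $f_1^{0,0}(k)=0$. By the octahedral axiom, the cofiber $C$ of $J\to kgl\to H\mathbb Z_{(\ell)}$ is the cofiber of $\psi-1\colon f_1\to f_1$.

On a group killed by $P(\psi)$, both the kernel and the cokernel of $\psi-1$ are killed by $P(1)$. So $P(1)^2$ kills $C^{q,w}(F)$. By Corollary 3.4, every element of $H$ lifts to $J^{q,w}(F)$, and hence to $B^\psi$.

*Step 3. Every element of $H$ killed by $\ell^\nu$ lifts to an element of $B^\psi$ killed by $\ell^\nu$.*

Such an element is the Bockstein $\delta$ of a class in $H^{q-1}(F,\mathbb Z/\ell^\nu(w))$. We may assume $q\ge1$. Put $j=w-q+1$. The proof of Lemma 3.1 also works for the modulus $2$. So it suffices to treat $\operatorname{tr}_{L/F}(a\cdot\delta b)$, where $a$ is a symbol and $b\in H^0(L,\mu_{\ell^\nu}^{\otimes j})$.

The class $b$ is defined over a good subfield $L_0\subset L$ that is finite over $k$. By (Q3) and (Q5), the groups $f_1^{1,j}(L_0)$ and $f_1^{2,j}(L_0)$ vanish. Therefore
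$$kgl^{1,j}(L_0)\to H^1(L_0,\mathbb Z_{(\ell)}(j))$$
is an isomorphism. The unique lift of $\delta b$ is fixed by $\psi$ and killed by $\ell^\nu$. Restriction to $L$, products with symbols, and transfer preserve both properties.

*Step 4. For each prime $\ell\neq\operatorname{char}F$ not invertible in $\Lambda$, there is an invariant section over $\mathbb Z_{(\ell)}$.*

First let $F$ be good, and put $A=\ker(B^\psi\to H)$. By (4.1), $P(1)A=0$.

The subgroup $A$ is pure in $B^\psi$. To see this, suppose that $y\in B^\psi$ and $\ell^\nu y\in A$. Step 3 gives $y'\in B^\psi$ with $\pi y'=\pi y$ and $\ell^\nu y'=0$. Then $\ell^\nu y=\ell^\nu(y-y')\in\ell^\nu A$.

A pure subgroup of finite exponent is a direct summand [Fu, Theorem 27.5]. With Step 2, this gives an invariant section.

If $F$ is not good, then $\ell$ is odd. Take an invariant section $s$ over $F'=F(\mu_\ell)$, and use $[F':F]^{-1}\operatorname{tr}\circ s\circ\operatorname{res}$.

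*Step 5. Gluing.*

We have invariant sections over $\mathbb Z[1/D]$, and over $\mathbb Z_{(\ell)}$ for each prime $\ell\mid D$ not invertible in $\Lambda$, including the characteristic.

Rationally, $B^\psi\to H$ is an isomorphism. Its inverse does not depend on $g$, because the Adams operations commute and act trivially on $H$. So all our sections agree rationally. The sequence
$$0\to\Lambda\to\mathbb Z[1/D]\oplus\bigoplus_\ell\mathbb Z_{(\ell)}\to\bigoplus_\ell\mathbb Q\to0,$$
with $\ell$ running over this finite set of primes, stays exact after tensoring with any abelian group. The sections therefore glue to a section over $\Lambda$. ∎

By Proposition 4.1, the sequences (2.1) tensored with $\Lambda$ break into split short exact sequences. This proves degeneration, the direct sum formula, and split injectivity.

Finally, $F(\sqrt{-1})$ is never exceptional. So an element of $\ker\iota_n$ dies in $K_n^M(F(\sqrt{-1}))$. By transfer, it is killed by $2$. This proves Theorem A. ∎

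## 5. Suslin's map over good fields

Theorem C is trivial for $n\le2$. Fix $n\ge3$, and put
$$i=\lfloor n/2\rfloor+1,\qquad r=n-i\ge1.$$
Let $X_w=\Omega^\infty f_w$. Then $\pi_nX_w(F)=K_n^{\ge w}(F)$, $X_1=BGL$, and $\Omega^{2,1}X_{w+1}=X_w$. Let $\epsilon_w\colon S^{2w,w}\to X_w$ be the unit. We keep the same name for a cohomology class and its pullbacks along the maps $X_{w+1}\to X_w$.

A class $c\in\widetilde H^{2n}_{et}(X_w,\mu_m^{\otimes n})$ can be pulled back to the constant space $X_w(F)$ over $\operatorname{Spec}F$. The Hurewicz map and the slant product then give homomorphisms
$$K_n^{\ge w}(F)\to K_n^{\ge w}(F;\mathbb Z/m)\to H_n(X_w(F);\mathbb Z/m)\to H^n_{et}(F,\mu_m^{\otimes n})=K_n^M(F)/m.$$
They are natural in $F$. We write $x\mapsto c(x)$ for the resulting operation.

We need one standard formula. Let $y$ be the product of $d\ge1$ Bott classes on $(\mathbb P^1)^d$ with a class $\xi\in K_0(Y)$, where $Y$ is a Grassmannian or a point. The Chow groups involved are torsion-free, and products of positive-degree Chern classes of $y$ vanish. Newton's identity gives
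$$c_n(y)=\pm(n-1)!\,\sigma^d\operatorname{ch}_{n-d}(\xi),\tag{5.1}$$
where $\sigma$ denotes $\mathbb P^1$-suspension. In particular,
$$\epsilon_n^*c_n=\pm(n-1)!,\qquad\epsilon_{n-1}^*c_n=0.\tag{5.2}$$

Recall Suslin's construction for infinite $F$ [Su, Theorem 3.4]. He proves that $H_n(GL_nF)=H_n(GL\,F)$. He also proves that sending $\{a_1,\dots,a_n\}$ to the class $a_1\times\dots\times a_n$ from the diagonal torus gives an isomorphism
$$K_n^M(F)\cong H_n(GL_nF)/\operatorname{im}H_n(GL_{n-1}F).$$
The map $h_n$ is the Hurewicz map followed by the projection to this quotient.

**Lemma 5.1.** *For infinite $F$ and $x\in K_n(F)$, we have $c_n(x)=\pm h_n(x)$ in $K_n^M(F)/m$.*

*Proof.* The space $X_1(F)$ is $BGL(F)^+$. Slant product with $c_n$ kills the image of $H_n(GL_{n-1}F)$, since $c_n$ vanishes in rank $n-1$. On the diagonal torus, $c_n$ is the product of the first Chern classes. So it sends $a_1\times\dots\times a_n$ to $\{a_1,\dots,a_n\}$, up to a sign depending only on $n$. ∎

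**Lemma 5.2.** *For every field $F$, the map $K_n^{\ge i}(F)\to K_n(F)/m$ is onto.*

*Proof.* Let $0\le w<i$ and $q=2w-n\le0$. We claim that $H=H^q(F,\mathbb Z_{(\ell)}(w))$ is divisible. For $q<0$, this holds because $H^q(F,\mathbb Z/\ell(w))=0$.

For $q=0$ we have $w>0$. Any class is defined over a finitely generated field $F_0$, and $U_{F_0}$ is infinite. The reductions of the class form an element of $\varprojlim_\nu H^0(F_0,\mu_{\ell^\nu}^{\otimes w})=0$. This proves the claim.

By (4.1), the cokernel of $K_n^{\ge w}(F)_{(\ell)}\to H$ has finite exponent, so it is zero. Thus $K_n^{\ge w+1}(F)_{(\ell)}\to K_n^{\ge w}(F)_{(\ell)}$ has divisible cokernel, and is onto modulo $m$. ∎

**Lemma 5.3** (after [K1]). *Let $F$ be good and $m$ sufficiently large. Put $L=F(\mu_m)$ and $G=\operatorname{Gal}(L/F)$. Then restriction is an isomorphism $K_n^M(F)/m\cong(K_n^M(L)/m)^G$.*

*Proof.* We may assume $U_F\ne1$. Take $m$ with $1+m\mathbb Z_\ell\subset U_F$. Let $u$ be a topological generator of $U_F$, with image $\gamma\in G$. Then $u^{|G|}-1$ is $m$ times a unit.

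Put $R=\mathbb Z_\ell[G]$ and $t=\gamma-u$. We have $R/t\cong\mu_m$ as Galois modules, and $tt'=m$ for some $t'\in R$. With $W=\mathbb Q_\ell/\mathbb Z_\ell(n-1)$, we get an exact sequence
$$0\to\mu_m^{\otimes n}\to R\otimes W\xrightarrow{\,t\,}R\otimes W\to0.$$
The group $H^{n-1}(F,R\otimes W)=K_{n-1}^M(L)\otimes\mathbb Q_\ell/\mathbb Z_\ell$ is divisible, so both $m$ and $t$ act surjectively on it. Consequently
$$H^n(F,\mu_m^{\otimes n})\cong\ker\bigl(t\mid H^n(F,R\otimes W)\bigr)\cong\ker\bigl(t\mid H^n(F,R\otimes\mu_m^{\otimes(n-1)})\bigr).$$

Choose a generator $\zeta$ of $\mu_m$. The isomorphism $R/m\to R\otimes\mu_m$ given by $\gamma^s\mapsto\gamma^s\otimes\gamma^s\zeta$ carries $t$ to $u(\gamma-1)\otimes1$. It carries $\ker t$ to the norm element tensored with $\mu_m$. Under Shapiro's lemma, the displayed isomorphism is therefore restriction onto $H^n(L,\mu_m^{\otimes n})^G$, up to a unit. ∎

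### Fields containing $\mu_m$

Let $M=S^1\cup_me^2$ and $k_m=k(\mu_m)$. A generator $\zeta$ of $\mu_m$ defines a pointed map $\lambda\colon M\to B\mathbb G_m\simeq\mathbb P^\infty$ over $k_m$.

By cellular approximation, the reduced diagonal of $M$ factors through $S^1\wedge S^1$. On that sphere, $\lambda\wedge\lambda$ factors through $[\zeta]\wedge[\zeta]$, which is stably zero by Lemma 3.2. Hence, in K-theory and in cohomology,
$$\lambda^*\text{ kills every product of two reduced classes.}\tag{5.3}$$

Let $\mathcal L$ be the universal line bundle, and put $\beta=\lambda^*(\mathcal L-1)\in K_2^{\ge1}(k_m;\mathbb Z/m)=K_2(k_m;\mathbb Z/m)$. An automorphism with $\zeta\mapsto\zeta^u$ sends $\beta$ to $\lambda^*(\mathcal L^u-1)$. By (5.3), this equals $u\beta$.

Let $L\supset k_m$. The image of $\beta^j$ generates $H^0(L,\mathbb Z/m(j))$. By (Q1), multiplication by this image is an isomorphism $K_q^M(L)/m\to H^q(L,\mathbb Z/m(q+j))$. So the classes $a\beta^j$ split the mod $m$ versions of (2.1), and
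$$K_n^{\ge i}(L;\mathbb Z/m)=\bigoplus_{j=0}^r\bigl(K_{n-2j}^M(L)/m\bigr)\beta^j.$$
Let $\operatorname{pr}$ be the projection to the summand $j=0$. It commutes with automorphisms of $L$, since each summand is preserved.

**Proposition 5.4.** *Let $c\in\widetilde H^{2n}_{et}(X_i,\mu_m^{\otimes n})$ be a class over $k$ with $\epsilon_{n-1}^*c=0$ and $\epsilon_n^*c=e\in\mathbb Z/m$. For every field $L\supset k_m$, we have $c=\pm e\cdot\operatorname{pr}$ on $K_n^{\ge i}(L;\mathbb Z/m)$.*

*Proof.* It suffices to evaluate $c$ on $\{a_1,\dots,a_q\}\beta^j$, where $q=n-2j$. This class is the specialization at $(a_1,\dots,a_q)$ of a pointed map over $k_m$,
$$\mathbb G_m^{\wedge q}\wedge\Sigma^{n-2}M\to X_{n-j}\to X_i,$$
given by the suspension of $\beta^j$. Pull back $c$ and slant with the top cell of $\Sigma^{n-2}M$. The result lies in
$$\widetilde H^n_{et}(\mathbb G_m^{\wedge q},\mu_m^{\otimes n})=H^{2j}_{et}(k_m,\mu_m^{\otimes2j}).$$

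For $j\ge2$ this group is zero, since $\operatorname{cd}_\ell k_m\le2$.

For $j=1$ we have $q=n-2$, and the map factors as
$$S^{2q,q}\wedge M\xrightarrow{1\wedge\lambda}S^{2q,q}\wedge\mathbb P^\infty\to X_{n-1}.$$
On the middle space, $c$ has the form $\sigma^q(\alpha z+\alpha'z^2)$, where $z=c_1(\mathcal L)$, $\alpha\in H^2_{et}(k,\mu_m)$ and $\alpha'\in\mathbb Z/m$. Restriction to $\mathbb P^1$ gives $\alpha=\pm\epsilon_{n-1}^*c=0$. Also $\lambda^*z^2=0$ by (5.3). So the value is zero.

For $j=0$, the universal symbol is $\epsilon_n$ up to sign. So the value is $\pm e\{a_1,\dots,a_n\}$. ∎

Now let $F$ be good, $m$ large, $L=F(\mu_m)$, and $x\in K_n^{\ge i}(F)$. By Lemma 5.3, there is a unique $a(x)\in K_n^M(F)/m$ restricting to $\operatorname{pr}(x_L)$. For every $c$ as in Proposition 5.4, injectivity of restriction gives
$$c(x)=\pm e\cdot a(x).\tag{5.4}$$
By (5.2), this applies to $c_n$:
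$$c_n(x)=\pm(n-1)!\,a(x).\tag{5.5}$$

## 6. Exceptional fields and the proof of Theorem C

Transfer from $F(\sqrt{-1})$ loses a factor of $2$. We recover it by dividing the universal class $c_n$ by $2$ on $X_i$. The topological analogue of this divisibility is part of the computations of Stong and Singer for connective covers of $BU$.

In 6.1–6.3 the base field is $\mathbb Q$. Let $\operatorname{Re}$ denote complex realization. It preserves colimits and finite products.

**Lemma 6.1.** *Let $Y$ be a pointed motivic space. If $\widetilde H_s(\operatorname{Re}Y;\mathbb F_2)=0$ for $s\le N$, then $\widetilde H^s_{et}(Y,\mathbb F_2)=0$ for $s\le N$.*

*Proof.* For a smooth variety $f\colon V\to\operatorname{Spec}\mathbb Q$, the complex $Rf_*\mathbb F_2$ of discrete Galois modules is bounded with finite cohomology. Let $\Xi(V_+)$ be its dual. This functor is $\mathbb A^1$-invariant and satisfies Nisnevich excision. So it extends to a colimit-preserving functor $\Xi$ on pointed motivic spaces.

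The underlying complex of $\Xi(Y)$ is $\widetilde C_*(\operatorname{Re}Y;\mathbb F_2)$, and
$$R\widetilde\Gamma_{et}(Y,\mathbb F_2)=R\operatorname{Hom}_{\mathrm{Gal}}(\Xi(Y),\mathbb F_2).$$
Both statements hold naturally for $Y=V_+$, by Artin's comparison theorem and duality. They follow for all $Y$ by taking colimits. If $\Xi(Y)$ has homology only in degrees greater than $N$, the displayed complex has cohomology only in degrees greater than $N$. ∎

**Lemma 6.2.** *For $w\ge1$, the map $\operatorname{Re}X_w\to\operatorname{Re}X_1=BU$ is the $(2w-1)$-connected cover, and $\operatorname{Re}\epsilon_w$ generates $\pi_{2w}$.*

*Proof.* Consider the fiber sequence of infinite loop objects
$$X_{w+1}\to X_w\to K(\mathbb Z(w),2w).$$
Its base is connected as a Nisnevich sheaf. So the base is the colimit of the bar construction $X_w\times X_{w+1}^{\bullet}$. Realization preserves this description, so it preserves this fiber sequence.

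By [V2, §3.4], the base realizes to $K(\mathbb Z,2w)$, and its bottom sphere realizes to a generator. That sphere lifts to $X_w$ through $\epsilon_w$. Assume inductively that $\operatorname{Re}X_w$ is the stated cover. Then $\mathbb Z=\pi_{2w}\operatorname{Re}X_w\to\pi_{2w}K(\mathbb Z,2w)$ is onto, hence bijective. So $\operatorname{Re}\epsilon_w$ is a generator, and $\operatorname{Re}X_{w+1}$ is the next cover. ∎

**Proposition 6.3.** *Consider $c_n\in\widetilde H^{2n}_{et}(X_i,\mathbb F_2)$.*

1. *If $n\ge5$, then $c_n=0$.*
2. *If $n=3$ or $4$, then $c_n$ is the étale image of $Sq^2\kappa_i$, where $\kappa_i\in\widetilde H^{2i}(X_i,\mathbb Z/2(i))$ is the fundamental motivic class.*

*Proof.* Put $d=i-r\in\{1,2\}$, so that $n=2r+d$. Let
$$b\colon S^{2d,d}\wedge X_r\to X_i$$
be adjoint to $X_r\simeq\Omega^{2d,d}X_i$. Its composite to $BGL$ classifies the product of $d$ Bott classes with the universal class.

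By Lemma 6.2 and Bott periodicity, $\operatorname{Re}b$ is the counit $\Sigma^{2d}\Omega^{2d}Y\to Y$ for $Y=\operatorname{Re}X_i$. The space $\Omega^{2d}Y$ is $(2r-1)$-connected. By Freudenthal's theorem, the cofiber of the counit is $(4r+2d)$-connected, and $4r+2d=2n$. By Lemma 6.1, $b^*$ is injective on $\widetilde H^{2n}_{et}(-,\mathbb F_2)$.

Let $N_s=s!\operatorname{ch}_s$ be the $s$-th Newton polynomial in the Chern classes. Formula (5.1) gives
$$b^*c_n=\pm\frac{(n-1)!}{(2r)!}\,\sigma^dN_{2r}.$$
The coefficient is $1$ or $2r+1$, and $N_{2r}\equiv N_r^2\bmod2$. Hence $b^*c_n=\sigma^d(N_r^2)$ modulo $2$.

Suppose $n\ge5$, so that $r\ge2$. By Lemmas 6.1 and 6.2, $\epsilon_r^*$ is injective on $\widetilde H^{2r}_{et}(X_r,\mathbb F_2)$. Since $\epsilon_r^*N_r=\pm r!$ is even, $N_r$ vanishes in this group. This proves (1).

Suppose $n=3$ or $4$, so that $r=1$. Then $b^*\kappa_i=\sigma^dc_1$. The operation $Sq^2$ is stable and $Sq^2c_1=c_1^2$ [V1]. So $b^*Sq^2\kappa_i=\sigma^d(c_1^2)=b^*c_n$, which proves (2). ∎

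**Proof of Theorem C.** The image of $h_n$ contains $(n-1)!K_n^M(F)$, since $h_n\iota_n=\pm(n-1)!$. For the converse, let $\ell^v$ be the exact power of a prime $\ell$ dividing $(n-1)!$. We must show that $h_n$ vanishes modulo $\ell^v$.

If $\ell=\operatorname{char}F$, then $K_n(F)/\ell^v$ is generated by symbols by (Q2), and we are done.

Otherwise take a large power $m$ of $\ell$. By Lemmas 5.1 and 5.2, it suffices to show that $c_n(x)\equiv0\bmod\ell^v$ for $x\in K_n^{\ge i}(F)$. For good $F$ this is (5.5). For odd $\ell$ it follows for every $F$ by transfer from $F(\mu_\ell)$. It remains to treat $\ell=2$ with $F$ exceptional.

*The cases $n=3,4$.* Here $v=1$ and $i=n-1$. By (Q1), the class $\kappa_i(x)\in H^{n-2}(F,\mathbb Z/2(n-1))$ is a sum of products of symbols with the generator $\tau\in H^0(F,\mathbb Z/2(1))$. The stable operation $Sq^2$ commutes with products with symbols, and $Sq^2\tau=0$ by instability [V1, Lemma 9.9]. Proposition 6.3(2) gives $c_n(x)\equiv0\bmod2$.

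*The case $n\ge5$.* Use the exact sequence
$$0\to\mu_m^{\otimes n}\to\mu_{2m}^{\otimes n}\to\mathbb F_2\to0,$$
whose first map is induced by multiplication by $2$ on $\mathbb Z_2(n)$. By Proposition 6.3(1), the class $c_n$ modulo $2m$ is the image of some $c'\in\widetilde H^{2n}_{et}(X_i,\mu_m^{\otimes n})$. In particular $c_n=2c'$ modulo $m$.

The map $H^2_{et}(\mathbb Q,\mu_m)\to H^2_{et}(\mathbb Q,\mu_{2m})$ is an inclusion of subgroups of the Brauer group. So (5.2) gives
$$\epsilon_{n-1}^*c'=0,\qquad\epsilon_n^*c'=\pm e,\qquad\text{where }e=(n-1)!/2.$$
Note that $e$ is even.

Let $E=F(\sqrt{-1})$, which is good, and put $a=a(x_E)\in K_n^M(E)/m$. By (5.4), $c'(x)_E=\pm ea$. Therefore
$$c_n(x)=2c'(x)=\operatorname{tr}_{E/F}\bigl(c'(x)_E\bigr)=\pm e\operatorname{tr}_{E/F}(a).$$

The class $a$ is invariant under $\operatorname{Gal}(E/F)$. This holds because $x$ is defined over $F$, $\operatorname{pr}$ is Galois-equivariant, and restriction from $E$ to $E(\mu_m)$ is injective. So $\operatorname{tr}_{E/F}(a)$ restricts to $2a$ over $E$.

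The kernel of $H^n_{et}(F,\mathbb F_2)\to H^n_{et}(E,\mathbb F_2)$ consists of the multiples of the class of $-1$. By (Q1), we can write
$$\operatorname{tr}_{E/F}(a)=\{-1\}y+2z\quad\text{in }K_n^M(F)/m.$$
Since $e$ is even and $2\{-1\}=0$, we conclude that $c_n(x)=\pm2ez=\pm(n-1)!\,z$. ∎

**Corollary 6.4.** *Theorem C also holds for every regular local ring $A$ containing an infinite field.*

*Proof.* The Nesterenko–Suslin extension of $h_n$ to such rings is natural and satisfies $h_n\iota_n=\pm(n-1)!$; see [AFW, §1]. The map $K_n^M(A)\to K_n^M(\operatorname{Frac}A)$ is universally injective [Ke, Theorem 6.1], so it is injective modulo $(n-1)!$. Apply Theorem C to the fraction field. ∎

## References

- [AFW] A. Asok, J. Fasel, B. Williams, *Motivic spheres and the image of the Suslin–Hurewicz map*, Invent. Math. 219 (2020); arXiv:1804.05030.
- [AT] S. Araki, H. Toda, *Multiplicative structures in mod q cohomology theories I*, Osaka J. Math. 2 (1965).
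- [BBX] T. Bachmann, R. Burklund, Z. Xu, *Motivic stable stems and Galois approximations of cellular motivic categories*, arXiv:2503.12060.
- [EM] S. Endo, T. Miyata, *On a classification of the function fields of algebraic tori*, Nagoya Math. J. 56 (1975).
- [Fu] L. Fuchs, *Infinite Abelian Groups I*, Academic Press, 1970.
- [GL] T. Geisser, M. Levine, *The K-theory of fields in characteristic p*, Invent. Math. 139 (2000).
- [K1] B. Kahn, *Deux théorèmes de comparaison en cohomologie étale; applications*, Duke Math. J. 69 (1993).
- [K2] B. Kahn, *K-theory of semi-local rings with finite coefficients and étale cohomology*, K-Theory 25 (2002).
- [K3] B. Kahn, *Divisibility properties of motivic cohomology*, arXiv:1801.06010; see also Appendix A.4 of arXiv:1805.07121.
- [Ke] M. Kerz, *The Gersten conjecture for Milnor K-theory*, Invent. Math. 175 (2009).
- [L1] M. Levine, *The homotopy coniveau tower*, J. Topol. 1 (2008).
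- [L2] M. Levine, *Convergence of Voevodsky's slice tower*, Doc. Math. 18 (2013); arXiv:1201.0279.
- [Mo] F. Morel, *$\mathbb A^1$-Algebraic Topology over a Field*, Lecture Notes in Math. 2052, 2012.
- [Ri] J. Riou, *Algebraic K-theory, $\mathbb A^1$-homotopy and Riemann–Roch theorems*, J. Topol. 3 (2010).
- [Rö] O. Röndigs, *Endomorphisms of the projective plane and the image of the Suslin–Hurewicz map*, arXiv preprint, 2021, version of December 2022.
- [RSO] O. Röndigs, M. Spitzweck, P. A. Østvær, *The first stable homotopy groups of motivic spheres*, Ann. of Math. 189 (2019); arXiv:1604.00365.
- [Su] A. Suslin, *Homology of $GL_n$, characteristic classes and Milnor K-theory*, Lecture Notes in Math. 1046, 1984.
- [V1] V. Voevodsky, *Reduced power operations in motivic cohomology*, Publ. Math. IHÉS 98 (2003).
- [V2] V. Voevodsky, *Motivic Eilenberg–MacLane spaces*, Publ. Math. IHÉS 112 (2010).
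- [V3] V. Voevodsky, *On motivic cohomology with $\mathbb Z/l$-coefficients*, Ann. of Math. 174 (2011).
- [W] C. Weibel, *The K-book*, Grad. Stud. Math. 145, AMS, 2013.
- [X] *Adjacent non-stable layers in the $\mathbb A^1$-homotopy of the special linear tower*, arXiv:2608.02510.
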